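\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{clm}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Growth rates of discrete approximate subgroups of $p$-adic linear groups}
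\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Kazhdan by showing that discrete approximate subgroups of $\GL_n$ over a local field can grow at rates which are impossible for discrete subgroups. We count the elements $g$ with $\|g\|,\|g^{-1}\|\le T$, so that lattices have growth exponent $h_n=\lfloor n^2/2\rfloor$. Using generalized locally compact models, we prove that for $n\ge 3$ a discrete approximate subgroup of $\SL_n(\Q_p)$ is either an approximate lattice or has exponent at most $n(n-1)/2$, and that this value is attained. For $n\ge 5$, we prove that no discrete subgroup of $\GL_n(\Q_p)$ has exponent strictly between $h_n-(n-2)$ and $h_n$. This interval contains $n(n-1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

Following Tao \cite{Tao}, one calls a subset $\Lambda$ of a group an \emph{approximate subgroup} if it contains the identity, is closed under inverses, and finitely many left translates of $\Lambda$ cover $\Lambda^2$. Discrete approximate subgroups of Euclidean spaces go back to Meyer \cite{Mey}. Bj\"orklund and Hartnick \cite{BH} began the systematic study of their non-commutative counterparts, with emphasis on the \emph{approximate lattices}, which are the analogues of lattices.

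Hrushovski \cite{Hru} proved that every approximate subgroup is, up to commensurability, the preimage of a compact set under a quasi-homomorphism to a locally compact group with a compact normal error set. Krupi\'nski and Pillay \cite{KP} constructed these \emph{generalized locally compact models} from the Ellis group of a locally compact flow. The strength of these models is that they exist without any invariant measure. They have led to the classification of approximate lattices in semisimple groups \cite{Hru} and in linear groups in characteristic zero \cite{Mac}.

Much less is known in infinite covolume. The introduction of \cite{Hru} records Kazhdan's proposal to study discrete approximate subgroups of $\GL_n$ over local fields through the number of their points in large balls, together with the following question: \emph{``Can growth rates be achieved for approximate subgroups that are not possible for subgroups?''} There is recent work on growth of approximate groups in hyperbolic groups \cite{SY} and on their Patterson--Sullivan theory \cite{Wea}, but as far as we know the question has remained open.

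Let $\|g\|$ be the largest absolute value of an entry of $g\in\GL_n(\Q_p)$. Put
\[
B_T:=\{g:\|g\|\le T,\ \|g^{-1}\|\le T\},\qquad
\delta(\Lambda):=\limsup_{T\to\infty}\frac{\log|\Lambda\cap B_T|}{\log T}.
\]
The largest possible exponent, which is that of lattices, is $h_n:=\lfloor n^2/2\rfloor$. For subgroups, property (T) produces a gap below the largest exponent. This was discovered by Corlette \cite{Cor} in rank one and extended by Leuzinger \cite{Leu} and Quint \cite{Qui}; see \cite{Ske} for a recent related result. In our normalization, Quint's method with Oh's bounds on matrix coefficients \cite{Oh} gives $\delta(\Gamma)\le n(n-1)/2$ for discrete subgroups $\Gamma$ of $\SL_n(\Q_p)$, $n\geq 3$, which are not lattices. We do not know of a better bound in the literature.

We show that this bound holds, and is sharp, for approximate subgroups, whereas for subgroups it can be improved. More precisely, for $n\ge3$ a discrete approximate subgroup $\Lambda$ of $\SL_n(\Q_p)$ which is not an approximate lattice satisfies
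\[
\delta(\Lambda)\le n(n-1)/2=h_n-\lfloor n/2\rfloor,
\]
and equality occurs (Theorem \ref{thm:main}). For $n\ge5$, every discrete subgroup $\Gamma$ of $\GL_n(\Q_p)$ satisfies
\[
\delta(\Gamma)=h_n\qquad\text{or}\qquad \delta(\Gamma)\le h_n-(n-2)
\]
(Theorem \ref{thm:subgroups}). So the answer to Kazhdan's question is positive, already at the level of exponents, and $n(n-1)/2$ is the largest new exponent in $\SL_n(\Q_p)$.

The classical gap theorems rest on the representation $L^2(G/\Gamma)$. An approximate subgroup has no quotient space, and our substitute comes from the generalized locally compact model. Dividing the target of the model by the group generated by the error set, we get a genuine homomorphism from $\langle\Lambda\rangle$ to a Lie group $L$. In the Zariski dense case its graph $E$ is discrete, and the matrix coefficients of $L^2((G\times L)/E)$ control the growth of $\Lambda$. The discreteness statement is close to results of \cite[Section 6]{Hru}, and we prove it by Zassenhaus' commutator argument. At the end we remove the error set by a vanishing theorem of Machado \cite{Mac}.

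The improvement for subgroups does not use models. By Tadi\'c's classification \cite{Tad}, a subgroup with exponent in the new gap forces a particular family of small representations to occur in $L^2(G/\Gamma)$. From this family we build a finite measure of Bowen--Margulis--Sullivan type on $G/\Gamma$ which has large dimension and is invariant under $\SL_2\times\SL_2$. Measure rigidity \cite{Rat,MT} then yields a lattice in a subgroup which cannot have one. That finiteness of such measures is very restrictive in higher rank was shown, for real groups, by Fr\k{a}czyk and Lee \cite{FL}.

Section \ref{sec:prelim} collects the results which we quote. Section \ref{sec:approx} treats approximate subgroups. Section \ref{sec:subgroups} treats subgroups and ends with the answer to Kazhdan's question and some further questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge3$ and
\[
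G:=\GL_n(\Q_p),\qquad G^0:=\{g\in G:|\det g|=1\},\qquad K:=\GL_n(\Z_p).
\]
We write $K_r:=1+p^rM_n(\Z_p)$ for $r\ge2$, and normalize Haar measure by $\vol(K)=1$. The group $K_2$ is torsion-free, and every finite subgroup of $G$ is conjugate into $K$. Hence the finite subgroups of $G$ have bounded order, and \emph{locally finite subgroups of $G$ are finite}. The notation $a\ll b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\ll b\ll a$.

\subsection{Approximate subgroups and their models}

Two approximate subgroups are \emph{commensurable} if each is covered by finitely many left translates of the other. An approximate subgroup is \emph{discrete} if it meets every compact set in a finite set. Then the same is true of its powers. Discreteness and $\delta$ depend only on the commensurability class.

A discrete approximate subgroup $\Lambda$ of a locally compact group $S$ is an \emph{approximate lattice} if $S=\Lambda F$ for a set $F$ of finite Haar measure. If $E$ is a lattice in a product $S\times L$ and $V\subseteq L$ is a compact symmetric neighborhood of the identity, then the projection of $E\cap(S\times V)$ to $S$ is called a \emph{model set}. Model sets are approximate lattices (see \cite{Hru,Mac}).

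The next fact is the existence of generalized locally compact models (\cite[Theorem 4.2]{Hru}, \cite[Section 3]{KP}), with the target normalized as in \cite[Section 5]{Hru}; see also \cite[Theorem 2.9]{Mac}.

\begin{fact}\label{fact:model}
Every approximate subgroup is commensurable with an approximate subgroup $\Lambda$, contained in the group it generates, for which there are a Lie group $H$, a closed normal subgroup $A\cong\R^N$ of $H$ with an $H$-invariant Euclidean norm, a ball $C\subseteq A$, and a map $f\colon\langle\Lambda\rangle\to H$ such that:
\begin{enumerate}
\item $f(\gamma\gamma')\in Cf(\gamma)f(\gamma')$ for all $\gamma,\gamma'\in\langle\Lambda\rangle$;
\item $f[\Lambda]$ is relatively compact;
\item the preimage of any compact set is covered by finitely many left translates of $\Lambda$.
\end{enumerate}
\end{fact}

We also need a special case of \cite[Theorem 1.3]{Mac}.

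\begin{fact}\label{fact:vanishing}
Let $\Lambda$ be an approximate lattice in $\SL_n(\Q_p)$, $n\geq3$, and let $\langle\Lambda\rangle$ act on a Euclidean space $A$ by linear isometries. Let $c\colon\langle\Lambda\rangle\to A$ be a map such that $c(\gamma\gamma')-c(\gamma)-\gamma c(\gamma')$ is bounded on $\Lambda^m\times\Lambda^m$ for every $m$. Then $c$ is bounded on $\Lambda$.
\end{fact}

\subsection{Spherical functions}

Our reference is \cite{Macd}. For a non-increasing $\lambda\in\Z^n$ put $a_\lambda:=\diag(p^{-\lambda_1},\dots,p^{-\lambda_n})$. Let
\[
\rho_m:=\Big(\frac{m-1}2,\frac{m-3}2,\dots,-\frac{m-1}2\Big),\qquad \rho:=\rho_n .
\]
Note that $\|\rho_m\|_1=\lfloor m^2/4\rfloor$. The sets $Ka_\lambda K$ partition $G$, and $\vol(Ka_\lambda K)\asymp p^{2\langle\rho,\lambda\rangle}$. The ball $B_{p^R}$ is the union of those with $\max_i|\lambda_i|\le R$. It follows that
\begin{equation}\label{eq:volume}
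T^{h_n}\ll\vol(B_T\cap G^0)\le\vol(B_T)\ll_\varepsilon T^{h_n+\varepsilon}.
\end{equation}
In particular, $\delta(\Lambda)\le h_n$ for every discrete approximate subgroup $\Lambda$.

Let $\varphi$ be a $K$-fixed vector in a unitary representation $\pi$ of $G$. By the Bochner--Godement theorem,
\[
\langle\pi(g)\varphi,\varphi\rangle=\int\omega(g)\,d\sigma_\varphi(\omega)
\]
for a finite positive measure $\sigma_\varphi$ on the set of spherical functions of irreducible unitary representations with a nonzero $K$-fixed vector. These representations were classified by Tadi\'c \cite{Tad}.

\begin{fact}\label{fact:tadic}
Every irreducible unitary representation of $G$ with a nonzero $K$-fixed vector is parabolically induced from a product of factors of two kinds: characters $\chi\circ\det$ of groups $\GL_m$, and characters $(\chi\circ\det)|\det|^s\otimes(\chi\circ\det)|\det|^{-s}$ of groups $\GL_m\times\GL_m$ with $0<s<1/2$. Here each $\chi$ is unitary and unramified.
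\end{fact}

The real part of the Satake parameter is obtained by concatenating the strings $\rho_m$ for the factors of the first kind and $(\rho_m+s,\rho_m-s)$ for those of the second. Let $\nu$ be its non-increasing rearrangement. The integral formula for $\omega$ and Harish-Chandra's estimate give
\begin{equation}\label{eq:spherical}
|\omega(a_\lambda)|\le C(1+\|\lambda\|_1)^C\,p^{\langle\nu-\rho,\lambda\rangle},
\end{equation}
with $C$ depending only on $n$ and $p$.

We say that $\omega$ has \emph{type $(n)$} if it is a character. It has \emph{type $(n-1,1)$} if it is induced from a unitary character of $\GL_{n-1}\times\GL_1$. If $\pi$ has no nonzero $G^0$-invariant vector, then $\sigma_\varphi$ gives no mass to type $(n)$. For $n\ge5$ put
\[
\alpha:=\diag(p^{-1},p^{-1},1,\dots,1,p,p).
\]

\begin{lemma}\label{lem:bounds}
The following estimates hold uniformly in $\omega$.
\begin{enumerate}
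\item If $\omega$ is not of type $(n)$, then $\int_{B_T}|\omega|\ll_\varepsilon T^{n(n-1)/2+\varepsilon}$.
\item If $n\ge5$ and $\omega$ is of neither type, then $\int_{B_T}|\omega|\ll_\varepsilon T^{h_n-(n-2)+\varepsilon}$, and $|\omega(g'\alpha^Rg)|\ll_{g,g'}p^{-5R/2}$ for $R\in\mathbb N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\langle\nu,\lambda\rangle$ is a convex function of each parameter $s\in[-1/2,1/2]$. For $s=\pm1/2$ the string $(\rho_m+s,\rho_m-s)$ is a rearrangement of $(\rho_{m+1},\rho_{m-1})$. So in \eqref{eq:spherical} we may replace $\nu$ by the rearrangement $\nu'$ of $(\rho_{n_1},\rho_{n_2},\dots)$, where $n_1\ge n_2\ge\dots$ is the partition of $n$ obtained by turning each pair $(m,m)$ of the second kind into $(m+1,m-1)$. We have $n_1\le n-1$ in case (1), and $n_1\le n-2$ in case (2).

Summing over $\lambda$, we get $\int_{B_T}|\omega|\ll_\varepsilon T^{e+\varepsilon}$ with
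\[
e=\|\rho\|_1+\|\nu'\|_1=\lfloor n^2/4\rfloor+\textstyle\sum_j\lfloor n_j^2/4\rfloor .
\]
The function $m\mapsto\lfloor m^2/4\rfloor$ is convex on $\mathbb N$. Hence $e$ is largest for the partition $(n-1,1)$ in case (1) and for $(n-2,2)$ in case (2). These give $n(n-1)/2$ and $h_n-(n-2)$, respectively.

In case (2), the two largest entries of $\nu'$ have sum at most
\[
\max\big(n_1-2,\ (n_1+n_2)/2-1\big)\le n-7/2,
\]
whereas for $\rho$ this sum is $n-2$. So $\langle\nu'-\rho,\lambda_0\rangle\le-3$ for $\lambda_0=(1,1,0,\dots,0,-1,-1)$. Since $g'\alpha^Rg\in Ka_\lambda K$ with $\lambda-R\lambda_0$ bounded, the last estimate follows.
\end{proof}

Matrix coefficients count points as follows. Let $L$ be a second countable locally compact group, possibly trivial, with a right Haar measure. Let $E\le G\times L$ be discrete. The product measure descends to a $G$-invariant measure on $X:=(G\times L)/E$. Let $\pi$ be the representation of $G$ on $L^2(X)$. For a compact neighborhood $W$ of the identity in $L$, put $\varphi(yE):=\sum_{e\in E}1_{K\times W}(ye)$. Unfolding gives
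\[
\langle\pi(g)\varphi,\varphi\rangle=\sum_{(\gamma,l)\in E}\vol(gK\cap K\gamma)\vol(W\cap Wl).
\]
So for every compact bi-$K$-invariant set $B$,
\begin{equation}\label{eq:count}
\int_B\langle\pi(g)\varphi,\varphi\rangle\,dg=\sum_{(\gamma,l)\in E,\ \gamma\in B}\vol(W\cap Wl).
\end{equation}
The same formula holds with $\SL_m(\Q_p)$ and $\SL_m(\Z_p)$ in place of $G$ and $K$.

\subsection{Invariant measures}

Let $S\le G$ be a subgroup generated by one-parameter unipotent subgroups. The first fact is a standard form of the Borel density theorem. The second is due to Ratner \cite{Rat} and Margulis--Tomanov \cite{MT}.

\begin{fact}\label{fact:borel}
Let $J$ be the group of $\Q_p$-points of an algebraic subgroup of $\GL_n$. Then $S$ fixes every point in the support of any finite $S$-invariant measure on $G/J$.
\end{fact}

\begin{fact}\label{fact:ratner}
Let $\Gamma$ be any discrete subgroup of $G$. Every $S$-invariant ergodic probability measure on $G/\Gamma$ is the $\Sigma$-invariant probability measure on a closed orbit of some closed subgroup $\Sigma\ge S$.
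\end{fact}

\section{Growth of discrete approximate subgroups}\label{sec:approx}

\subsection{The homogeneous space of a model}\label{subsec:space}

We first deal with the case in which no model is needed.

\begin{lemma}\label{lem:notdense}
If a discrete approximate subgroup $\Lambda$ is contained in a proper algebraic subgroup of $\SL_n$, then $\delta(\Lambda)\le n(n-1)/2$.
\end{lemma}

\begin{proof}
Let $J$ be the group of $\Q_p$-points of this subgroup, with left Haar measure $dj$ and modular function $\Delta$. The measure $\tau:=\Delta^{-1/2}dj$ on $G$ is positive definite, and the associated representation $\pi$ is the one unitarily induced from the trivial representation of $J$ \cite{Bla}. The image $\varphi$ of $1_K$ in $\pi$ satisfies $\int_{B_T}\langle\pi(g)\varphi,\varphi\rangle dg=\tau(B_T)$.

The square of the absolute value of a $G^0$-invariant vector of $\pi$ is a finite $\SL_n(\Q_p)$-invariant measure on $G/J$. By Fact \ref{fact:borel}, it vanishes. So Lemma \ref{lem:bounds}(1) gives $\tau(B_T)\ll_\varepsilon T^{n(n-1)/2+\varepsilon}$.

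Choose $r$ with $\Lambda^2\cap K_r=\{1\}$. The sets $\gamma(J\cap K_r)$, for $\gamma\in\Lambda\cap B_T$, are disjoint subsets of $B_T$ of measure $\Delta(\gamma)^{-1/2}\tau(J\cap K_r)$. The set $\Lambda\cap B_T$ is symmetric, and $\Delta(\gamma)^{-1/2}+\Delta(\gamma^{-1})^{-1/2}\ge2$. Hence $|\Lambda\cap B_T|\ll\tau(B_T)$.
\end{proof}

Now let $\Lambda\subseteq\SL_n(\Q_p)$ be a discrete approximate subgroup with a model $f\colon\Gamma\to H$ as in Fact \ref{fact:model}, where $\Gamma:=\langle\Lambda\rangle$. The error set lies in $A$, so $\gamma\mapsto\bar\gamma:=f(\gamma)A$ is a homomorphism. Let $L$ be the closure of its image in $H/A$. As $\Gamma$ is countable, $L$ is a second countable Lie group. It acts on $A$ by linear isometries, and so does $\Gamma$. Put
\[
E:=\{(\gamma,\bar\gamma):\gamma\in\Gamma\}\le G\times L .
\]

Choose a section $s\colon H/A\to H$ sending relatively compact sets to relatively compact sets. Write $f(\gamma)=c(\gamma)s(\bar\gamma)$ with $c(\gamma)\in A$. By Fact \ref{fact:model}, for every relatively compact $V\subseteq L$ we have:
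\begin{itemize}
\item[(a)] $c(\gamma\gamma')-c(\gamma)-\gamma c(\gamma')$ is bounded on the set of pairs with $\bar\gamma,\bar\gamma'\in V$;
\item[(b)] for every $D$, the set $\{\gamma:\bar\gamma\in V,\ \|c(\gamma)\|\le D\}$ is covered by finitely many left translates of $\Lambda$.
\end{itemize}

\begin{lemma}\label{lem:discrete}
If $\Gamma$ is Zariski dense in $\SL_n$, then $E$ is discrete.
\end{lemma}

\begin{proof}
We write $[x,y]=xyx^{-1}y^{-1}$, and $|\gamma|$ for the operator norm of $\gamma-1$ on $A$. Choose a relatively compact symmetric neighborhood $V$ of the identity in $L$ such that $[x,y]\in V$ for all $x,y\in V$, and $|\gamma|\le1/4$ whenever $\bar\gamma\in V$. For $\bar\gamma,\bar w\in V$, property (a) gives
\[
c([\gamma,w])=(1-\gamma w\gamma^{-1})c(\gamma)+\gamma(1-w\gamma^{-1}w^{-1})c(w)+O(1).
\]
So there is a constant $D$ such that for all these $\gamma,w$,
\begin{equation}\label{eq:contract}
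\|c([\gamma,w])\|\le|w|\,\|c(\gamma)\|+\tfrac14\|c(w)\|+D,
\qquad |[\gamma,w]|\le2|\gamma||w|\le\tfrac12|w| .
\end{equation}
By (b), there is $r$ such that no nontrivial $\gamma\in\Gamma\cap K_r$ satisfies both $\bar\gamma\in V$ and $\|c(\gamma)\|\le2D+1$.

For neighborhoods $K'\subseteq K_r$ and $V'\subseteq V$ of the identity elements, let $\Gamma(K',V')$ be the group generated by all $\gamma\in\Gamma\cap K'$ with $\bar\gamma\in V'$. Fix finitely many of these generators. By \eqref{eq:contract}, every sufficiently long iterated commutator $w=[\gamma_k,[\dots,[\gamma_2,\gamma_1]\dots]]$ in them satisfies $\|c(w)\|\le2D+1$. Also $w\in K_r$ and $\bar w\in V$, so $w=1$. Thus $\Gamma(K',V')$ is locally nilpotent. Being linear, it is solvable.

Choose $(K',V')$ so that the identity component $\mathbf R$ of the Zariski closure of $\Gamma(K',V')$ has the least possible dimension. Then $\mathbf R$ does not change when $K'$ and $V'$ shrink. Conjugation by an element of $\Gamma$ takes neighborhoods of the identity to neighborhoods of the identity, so $\Gamma$ normalizes $\mathbf R$. By Zariski density, $\mathbf R$ is a connected solvable normal subgroup of $\SL_n$, hence trivial. So $\Gamma(K',V')$ is a finite subgroup of $K_r$, and therefore trivial. This means that $E\cap(K'\times V')=\{1\}$.
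\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $\Lambda$ be a discrete approximate subgroup of $\SL_n(\Q_p)$. Then either $\delta(\Lambda)\le n(n-1)/2$, or $\Lambda$ is an approximate lattice commensurable with a model set and $\delta(\Lambda)=h_n$. Moreover, there is such a $\Lambda$ with $\delta(\Lambda)=n(n-1)/2$.
\end{theorem}

The last assertion is proved in Subsection \ref{subsec:example}.

\begin{proof}[Proof of the dichotomy]
Assume that $\delta(\Lambda)>n(n-1)/2$. Passing to a commensurable approximate subgroup, we may use the notation of Subsection \ref{subsec:space}. By Lemmas \ref{lem:notdense} and \ref{lem:discrete}, $E$ is discrete. Put $X:=(G\times L)/E$. Choose a compact neighborhood $W$ of the identity in $L$ so large that $\vol(W\cap W\bar\gamma)$ is bounded below for $\gamma\in\Lambda$. Take $\varphi$ as in \eqref{eq:count}, and write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ is the projection of $\varphi$ to the $G^0$-invariant vectors. Finally, put
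\[
\Lambda^+:=\{\gamma\in\Gamma:\bar\gamma\in W^{-1}W\}\supseteq\Lambda .
\]

(1) \emph{$\varphi_0\neq0$ and $|\Lambda^+\cap B_T|\gg T^{h_n}$ for large $T$.}

Apply \eqref{eq:count} to $B_T\cap G^0$, and Lemma \ref{lem:bounds}(1) to $\sigma_{\varphi_1}$. We get
\[
\sum_{\gamma\in\Gamma\cap B_T}\vol(W\cap W\bar\gamma)=\|\varphi_0\|^2\vol(B_T\cap G^0)+O_\varepsilon\big(T^{n(n-1)/2+\varepsilon}\big).
\]
The left-hand side is $\gg|\Lambda\cap B_T|$, so $\varphi_0\ne0$. It is also $\ll|\Lambda^+\cap B_T|$, and \eqref{eq:volume} gives the second assertion.

(2) \emph{$\Lambda^+$ is a model set in $\SL_n(\Q_p)$.}

The function $\varphi$, and hence $\varphi_0$, is supported on $X^0:=(G^0\times L)/E$. The lift of $\varphi_0$ to $G^0\times L$ is a function of the $L$-coordinate, invariant under a dense subgroup of $L$. So it is constant almost everywhere, and $X^0$ has finite measure. Left translation by $L$ multiplies this measure by a modular character, so $L$ is unimodular. Since $G^0/\SL_n(\Q_p)$ is compact, $E$ is a lattice in $\SL_n(\Q_p)\times L$.

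(3) \emph{$\Lambda$ is commensurable with $\Lambda^+$.}

By (2), $\Lambda^+$ is an approximate lattice, and it generates $\Gamma$. By (a) and Fact \ref{fact:vanishing}, $c$ is bounded on $\Lambda^+$. By (b), finitely many left translates of $\Lambda$ cover $\Lambda^+$.

By (1) and (3), $\delta(\Lambda)=h_n$.
\end{proof}

\subsection{Case study of the affine group}\label{subsec:example}

Let $\mathbf H\le\SL_n$ be the group of matrices $\left(\begin{smallmatrix}g&u\\0&1\end{smallmatrix}\right)$ with $g\in\SL_{n-1}$ and $u$ a column vector. Fix a compact neighborhood $W$ of the identity in $\SL_{n-1}(\R)$. Let $\Omega$ be a compact symmetric neighborhood of the identity in $\mathbf H(\R)$ which contains all such matrices with $g\in W^{-1}W$ and $u\in[0,1]^{n-1}$. Put
\[
\Lambda_{\mathrm{aff}}:=\mathbf H(\Z[1/p])\cap\Omega,
\]
regarded as a subset of $\SL_n(\Q_p)$.

\begin{proposition}\label{prop:example}
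$\Lambda_{\mathrm{aff}}$ is a discrete approximate subgroup with $\delta(\Lambda_{\mathrm{aff}})=n(n-1)/2$.
\end{proposition}

\begin{proof}
Cover $\Omega^2$ by finitely many left translates of an open set $O$ with $O^{-1}O\subseteq\Omega$. The elements of $\Lambda_{\mathrm{aff}}^2$ in one such translate lie in one left translate of $\Lambda_{\mathrm{aff}}$. So $\Lambda_{\mathrm{aff}}$ is an approximate subgroup. It is discrete because $\Z[1/p]$ is discrete in $\Q_p\times\R$. The upper bound on $\delta$ is Lemma \ref{lem:notdense}.

Let $m:=\lfloor(n-1)/2\rfloor$ and $T:=p^R$. Let $B$ be the double coset of $\SL_{n-1}(\Z_p)$ containing the diagonal matrix with $m$ entries $p^{-R}$, $m$ entries $p^R$, and one entry $1$ if $n$ is even. Then $\vol(B)\asymp T^{h_{n-1}}$. The group $\SL_{n-1}(\Z[1/p])$ is a lattice in $\SL_{n-1}(\Q_p)\times\SL_{n-1}(\R)$, and it is dense in the real factor. So $\SL_{n-1}(\Q_p)$ acts ergodically on the quotient, and the action is mixing by the Howe--Moore theorem \cite{HM}. By \eqref{eq:count}, for large $R$ there are $\gg T^{h_{n-1}}$ elements $g\in\SL_{n-1}(\Z[1/p])$ which lie in $B$ and in $W^{-1}W$.

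For such a $g$, the matrix $\left(\begin{smallmatrix}g&u\\0&1\end{smallmatrix}\right)$ lies in $B_T$ if and only if $u$ belongs to $p^{-R}(\Z_p^{n-1}\cap g\Z_p^{n-1})$. This group contains $\Z_p^{n-1}$ with index $T^{n-1-m}$. Each coset of $\Z_p^{n-1}$ has a representative in $(\Z[1/p]\cap[0,1))^{n-1}$. Therefore
\[
|\Lambda_{\mathrm{aff}}\cap B_T|\gg T^{h_{n-1}+n-1-m}=T^{n(n-1)/2}.\qedhere
\]
\end{proof}

\section{Subgroup case}\label{sec:subgroups}

In this section $n\ge5$.

\begin{theorem}\label{thm:subgroups}
Let $\Gamma$ be a discrete subgroup of $\GL_n(\Q_p)$. Then either $\Gamma\cap G^0$ is a lattice in $G^0$ and $\delta(\Gamma)=h_n$, or $\delta(\Gamma)\le h_n-(n-2)$.
\end{theorem}

The proof is given in Subsection \ref{subsec:proof}, after some preparation.

Write $\Q_p^n=V_+\oplus V_0\oplus V_-$ for the eigenspaces of $\alpha$ with eigenvalues $p^{-1},1,p$. Their dimensions are $2$, $n-4$, $2$. Let $\fg:=M_n(\Q_p)=\bigoplus_{|i|\le2}\fg_i$, where $\Ad(\alpha)$ acts on $\fg_i$ as $p^{-i}$. Let $Z$ be the centralizer of $\alpha$. Let $N^\pm$ be the unipotent group with Lie algebra $\fg_{\pm1}\oplus\fg_{\pm2}$, and put $P^\pm:=ZN^\pm$. Finally, put
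\[
M:=\SL(V_+)\times\SL(V_-),\qquad U_R:=\alpha^RK_2\alpha^{-R}\cap\alpha^{-R}K_2\alpha^R .
\]
The group $M$ is normal in $Z$, and we denote its Lie algebra by $\fm$.

\subsection{A finite invariant measure}

\begin{lemma}\label{lem:limit}
Let $\omega$ be of type $(n-1,1)$, and let $g,g'\in G$. The sequence $p^{2R}\omega(g'\alpha^Rg)$, $R\in\mathbb N$, is bounded by a constant depending only on $g,g'$, and it has a limit $b_\omega(g',g)$. Moreover, $b_\omega(g',mg)=b_\omega(g',g)$ for $m\in M$, and $b_\omega(1,1)>0$.
\end{lemma}

\begin{proof}
For some $s$ with real part $-n/2$ and some unitary unramified $\chi$, the representation is realized on functions $F$ on $\Q_p^n\setminus\{0\}$ with $F(tv)=|t|^sF(v)$. The action is
\[
(\pi(g)F)(v)=\chi(\det g)|\det g|^{-1/2}F(g^{-1}v),
\]
and the spherical vector is $F_0(v)=\|v\|^s$. Write $v=(x,y,z)\in V_+\oplus V_0\oplus V_-$. Up to a constant independent of $\omega$, the inner product of $F$ and $F'$ is the integral of $F\overline{F'}$ over the set $\|y\|=1$. Substituting $p^Rz$ for $z$, we get
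\[
p^{2R}\langle\pi(\alpha^R)F,F'\rangle=\int_{\|y\|=1}F(p^Rx,y,z)\,\overline{F'(x,y,p^Rz)}\,dx\,dy\,dz .
\]

Take $F=\pi(g)F_0$ and $F'=\pi(g'^{-1})F_0$. The integrand is bounded by a constant depending on $g,g'$ times $\max(1,\|x\|)^{-n/2}\max(1,\|z\|)^{-n/2}$. This is integrable, since $n/2>2$. So the limit exists and equals
\[
\int_{\|y\|=1}\Big(\int_{V_-}F(0,y,z)\,dz\Big)\overline{\Big(\int_{V_+}F'(x,y,0)\,dx\Big)}\,dy .
\]
It does not change when $F$ is translated by an element of $M$. For $F=F'=F_0$, both inner integrals equal $(1-p^s)/(1-p^{2+s})\neq0$.
\end{proof}

Let $\Gamma\le G$ be discrete, $X:=G/\Gamma$, and let $\pi$ be the representation on $L^2(X)$. Let $\varphi\ge0$ be the vector from \eqref{eq:count}, with $L$ trivial.

\begin{proposition}\label{prop:measure}
Assume that $\sigma_\varphi$ gives zero mass to type $(n)$ and positive mass to type $(n-1,1)$. Then there is a nonzero finite $M$-invariant measure $\mu$ on $X$ such that
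\begin{equation}\label{eq:frostman}
\mu(U_Rx)\ll p^{4R}\vol(U_R)\qquad\text{uniformly in }x\in X,\ R\in\mathbb N .
\end{equation}
\end{proposition}

\begin{proof}
For a compact subgroup $U$, let $\Pi_U$ denote averaging over $U$. Put $\psi^\pm_R:=p^{2R}\pi(\alpha^{\pm R})\varphi\ge0$. By Lemmas \ref{lem:bounds}(2) and \ref{lem:limit} and dominated convergence,
\begin{equation}\label{eq:b}
\lim_{R\to\infty}p^{2R}\langle\pi(\alpha^R)\varphi,\varphi\rangle=:b>0 .
\end{equation}

(1) \emph{For every compact open subgroup $U$, the sequence $\Pi_U\psi_R^\pm$ converges weakly in $L^2(X)$ to a function $F^\pm_U$. The measures $\psi^\pm_R\,dx$ converge vaguely to an $M$-invariant Radon measure $\nu^\pm$.}

The order-reversing permutation matrix lies in $K$, normalizes $M$ and conjugates $\alpha$ to $\alpha^{-1}$. So it is enough to treat the sign $+$. By the same two lemmas,
\[
\|\Pi_K\psi_R^+\|^2=p^{4R}\int|\omega(\alpha^R)|^2\,d\sigma_\varphi(\omega)
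\]
is bounded. For open $U\le K$ we have $0\le\Pi_U\psi_R^+\le[K:U]\,\Pi_K\psi^+_R$. It follows that $\Pi_U\psi_R^+$ is bounded in $L^2(X)$ for every compact open $U$. Hence so is $\Pi_U\pi(m)\psi_R^+=\pi(m)\Pi_{m^{-1}Um}\psi_R^+$, for each $m\in M$.

These sequences lie in the closed span of the vectors $\pi(g)\varphi$, and $\Pi_U\pi(g)\varphi$ is a finite linear combination of such vectors. Moreover,
\[
\langle\pi(m)\psi_R^+,\pi(g)\varphi\rangle=\int p^{2R}\omega(g^{-1}\alpha^Rm)\,d\sigma_\varphi(\omega)
\]
converges to a limit independent of $m\in M$. So $\Pi_U\pi(m)\psi^+_R$ has a weak limit independent of $m$. Testing against indicator functions of $U$-orbits proves (1).

Note that $F_U^\pm$ is the density of $\Pi_U\nu^\pm$. The function $\psi_R^\pm$ is invariant under $\alpha^{\pm R}K\alpha^{\mp R}$, so $\nu^\pm$ is invariant under $(K\cap Z)N^\pm$. It is also clear from the definition that the image of $\nu^\pm$ under $\alpha^{\mp1}$ is $p^2\nu^\pm$.

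Call an open subgroup $U\le K_2$ \emph{adapted} if $U=(U\cap N^+)(U\cap Z)(U\cap N^-)$. The groups $K_r$ and $U_R$ are adapted, and so is any $Z$-conjugate of $K_r$ which lies in $K_2$. Since $K_2$ is torsion-free, it acts freely on $X$. Thus, $\vol(Ux)=\vol(U)$ for adapted $U$.

(2) \emph{There is a Radon measure $\mu$ on $X$ such that for all adapted $U$ and all $x$,}
\begin{equation}\label{eq:product}
\mu(Ux)=\vol(U)F_U^+(x)F_U^-(x)=\nu^+(Ux)\,\nu^-(Ux)/\vol(U).
\end{equation}

Put $U^\pm:=U\cap P^\pm$. Then $U=U^+U^-$, so $\Pi_U=\Pi_{U^+}\Pi_{U^-}=\Pi_{U^-}\Pi_{U^+}$. For large $R$ and $R'$, the function $\psi_R^+$ is $U^+$-invariant and $\psi_{R'}^-$ is $U^-$-invariant. Hence $\Pi_{U^+}(\psi_R^+\psi_{R'}^-)=\psi_R^+\cdot\Pi_U\psi^-_{R'}$, and so
\begin{equation}\label{eq:independent}
\Pi_U(\psi_R^+\psi_{R'}^-)=\Pi_U\psi_R^+\cdot\Pi_U\psi_{R'}^- .
\end{equation}
Weak convergence of $U$-invariant functions implies pointwise convergence. So the measures $\psi_R^+\psi_{R'}^-\,dx$ converge vaguely as $R,R'\to\infty$, and their limit $\mu$ satisfies \eqref{eq:product}.

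(3) \emph{$\mu$ is $M$-invariant and has total mass $b$.}

For $m\in M$ and large $r$, both $K_r$ and $mK_rm^{-1}$ are adapted. By \eqref{eq:product} and the invariance of $\nu^\pm$, we get $\mu(mK_rx)=\mu(K_rx)$ for all $x$. This proves invariance. By \eqref{eq:product}, \eqref{eq:independent} and \eqref{eq:b},
\begin{align*}
\mu(X)=\langle F_U^+,F_U^-\rangle&=\lim_{R'}\lim_R\langle\Pi_U\psi_R^+,\Pi_U\psi_{R'}^-\rangle=\lim_{R'}\lim_R\langle\psi_R^+,\psi_{R'}^-\rangle\\
&=\lim_{R'}\lim_Rp^{2(R+R')}\langle\pi(\alpha^{R+R'})\varphi,\varphi\rangle=b .
\end{align*}

(4) \emph{$\mu$ satisfies \eqref{eq:frostman}.}

Put $U':=\alpha^RK_2\alpha^{-R}$. Then $U'\cap P^-=U_R\cap P^-$, and $\nu^+$ is invariant under both $U'\cap P^+$ and $U_R\cap P^+$. So
\[
\Pi_{U_R}\nu^+=\Pi_{U_R\cap P^-}\nu^+=\Pi_{U'}\nu^+ ,
\]
and therefore $F^+_{U_R}=p^{2R}\pi(\alpha^R)F^+_{K_2}$. The function $F^+_{K_2}$ is square integrable and constant on the orbits of $K_2$, which all have the same volume. Hence it is bounded, and $F^+_{U_R}\ll p^{2R}$. Symmetrically, $F^-_{U_R}\ll p^{2R}$. Now apply \eqref{eq:product}.
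\end{proof}

\subsection{Closed orbits}

Put $\fw_0:=\fg_0$, and $\fw_i:=\fg_i\oplus\fg_{-i}$ for $i=1,2$. As an $M$-module, $\fw_0$ is a sum of trivial and three-dimensional irreducible modules, $\fw_1$ is a sum of two-dimensional ones, and $\fw_2$ is a sum of four-dimensional ones. So every Lie subalgebra $\fj\supseteq\fm$ of $\fg$ is the direct sum of the spaces $\fj\cap\fw_i$. For such $\fj$ define
\[
d(\fj):=\dim\big(\fw_1/(\fj\cap\fw_1)\big)+2\dim\big(\fw_2/(\fj\cap\fw_2)\big).
\]
This number is invariant under conjugation by $Z$.

\begin{lemma}\label{lem:null}
Let $\mu$ satisfy \eqref{eq:frostman}. Let $J\le G$ be a closed subgroup whose Lie algebra $\fj$ contains $\fm$ and has $d(\fj)>4$. Then $\mu(ZJx)=0$ for every $x\in X$.
\end{lemma}

\begin{proof}
Put $Z_0:=Z\cap K_2$, so that $Z_0\le U_R$ for all $R$. For large $r$, the set $J_0:=\exp(\fj\cap p^rM_n(\Z_p))$ is a compact open subgroup of $J$. We have $U_R=\exp\mathfrak u_R$, where
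\[
\mathfrak u_R:=\bigoplus_{i=0}^2p^{2+iR}\big(\fw_i\cap M_n(\Z_p)\big).
\]
The exponential map carries Haar measure on the Lie algebra to Haar measure on $J_0$, and likewise for $K_2$. Hence
\[
[J_0:J_0\cap U_R]\asymp p^{R\sum_ii\dim(\fj\cap\fw_i)},\qquad\vol(U_R)\asymp p^{-R\sum_ii\dim\fw_i}.
\]
The set $Z_0J_0x$ is covered by $[J_0:J_0\cap U_R]$ orbits of $U_R$. By \eqref{eq:frostman}, its measure is $\ll p^{(4-d(\fj))R}$ for every $R$, so it is zero. The same applies to $zJz^{-1}$ for $z\in Z$. Finally, $ZJx$ is a countable union of sets $Z_0(zJ_0z^{-1})x'$.
\end{proof}

The next lemma is the point at which $p$-adic groups differ from real ones.

\begin{lemma}\label{lem:nolattice}
Let $\Sigma\le G$ be a closed subgroup which contains $M$ and has a lattice. If its Lie algebra $\fs$ satisfies $d(\fs)\le4$, then $\Sigma\ge\SL_n(\Q_p)$.
\end{lemma}

\begin{proof}
A proper $M$-submodule of $\fw_2$ has codimension at least $4$, so $\fw_2\subseteq\fs$. Hence $\fs\supseteq\mathfrak{sl}(Y)$, where $Y:=V_+\oplus V_-$. We have $\fw_1=(Y\otimes V_0^*)\oplus(V_0\otimes Y^*)$, and the $\mathfrak{sl}(Y)$-modules $Y$ and $Y^*$ are not isomorphic. So
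\[
\fs\cap\fw_1=(Y\otimes S)\oplus(S'\otimes Y^*)
\]
for subspaces $S\subseteq V_0^*$ and $S'\subseteq V_0$ whose codimensions add up to at most $1$.

If a matrix unit $e_{ab}$ lies in $\fs\cap\fw_1$, then $\Sigma$ contains $1+te_{ab}$ for small $t$. Conjugating by diagonal elements of $M$, we get this for all $t$. If $\fw_1\subseteq\fs$, these root subgroups generate $\SL_n(\Q_p)$, and we are done.

Suppose that $\fw_1\not\subseteq\fs$. Applying the transpose-inverse automorphism and conjugating by $\GL(V_0)$ if necessary, we may assume that $S'=V_0$ and that $S$ is the annihilator of a basis vector $v\in V_0$. Taking brackets, we see that $\fs$ contains $\mathfrak h_v:=\{\xi\in\mathfrak{sl}_n:\xi v=0\}$. For linearly independent $v,v'$ we have $\mathfrak h_v+\mathfrak h_{v'}=\mathfrak{sl}_n\not\subseteq\fs$. Since $\Sigma$ normalizes $\fs$, it follows that $\Sigma$ stabilizes the line $\Q_pv$.

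Let $N$ be the intersection of $\Sigma$ with the unipotent radical of the stabilizer of this line. It is a closed normal subgroup of $\Sigma$. It is not compact, as it contains $1+v\otimes Y^*$. Let $O$ be a compact open subgroup of $\Sigma$. The unipotent radical is a vector space on which $O$ acts linearly, so it is an increasing union of compact open $O$-invariant subgroups. Thus $ON$ is a noncompact open subgroup of $\Sigma$ and an increasing union of compact open subgroups. A discrete subgroup of $ON$ is therefore locally finite, and so finite. But a lattice in $\Sigma$ meets the open subgroup $ON$ in a lattice. This is a contradiction.
\end{proof}

The proof of the following lemma uses Richardson's tangent space argument \cite{Ric}.

\begin{lemma}\label{lem:countable}
Let $J\le G$ be a closed subgroup with Lie algebra $\fj$. Then the set $\mathcal Y_J:=\{g\in G:\fm\subseteq\Ad(g)\fj\}$ is a union of countably many double cosets $ZgJ$.
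\end{lemma}

\begin{proof}
It is clearly a union of such double cosets, so it suffices to show that each of them is open in $\mathcal Y_J$. Replacing $J$ by a conjugate, we may assume that $\fm\subseteq\fj$ and work near $g=1$. Choose an $M$-invariant complement $\mathfrak r$ to $\fg_0+\fj$ in $\fg$. It has no nonzero $M$-invariant vector. Every $g$ close to $1$ has the form $z\exp(\xi)j$, with $z\in Z$, $j\in J$ and $\xi\in\mathfrak r$ small.

If $g\in\mathcal Y_J$, then for every $\eta$ in a fixed basis of $\fm$,
\[
\Ad(\exp(-\xi))\eta=\eta-[\xi,\eta]+O(\|\xi\|^2)\in\fj .
\]
As $[\xi,\eta]\in\mathfrak r$ and $\mathfrak r\cap\fj=0$, this gives $[\xi,\eta]=O(\|\xi\|^2)$. On the other hand, $\max_\eta\|[\xi,\eta]\|\gg\|\xi\|$. Hence $\xi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:subgroups}}\label{subsec:proof}

If $\Gamma\cap G^0$ is a lattice in $G^0$, then it is cocompact, because $K_2$ acts freely on the quotient. In this case $\delta(\Gamma)=h_n$ by \eqref{eq:volume}.

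Assume that it is not a lattice. Then $X$ has no nonzero finite $G^0$-invariant measure. Averaging over $K$, we see that it has no nonzero finite $\SL_n(\Q_p)$-invariant measure either. In particular, $\sigma_\varphi$ gives no mass to type $(n)$. If it gives no mass to type $(n-1,1)$, then \eqref{eq:count} and Lemma \ref{lem:bounds}(2) yield $\delta(\Gamma)\le h_n-(n-2)$, as required. So suppose that it gives positive mass to this type, and take $\mu$ from Proposition \ref{prop:measure}. We will reach a contradiction.

Let $\mathcal J$ be the family of groups of $\Q_p$-points of the identity components of the Zariski closures of subgroups of $\Gamma$.

\begin{clm}
$\mathcal J$ is countable.
\end{clm}

\begin{proof}
Let $\Delta\le\Gamma$. Choose a finitely generated subgroup of $\Delta$ whose Zariski closure has the largest possible dimension, and let $\mathbf J$ be the identity component of this closure. Every larger finitely generated subgroup of $\Delta$ gives the same $\mathbf J$. So $\Delta$ normalizes $\mathbf J$, and its image in the group of $\Q_p$-points of the linear algebraic group $N_{\GL_n}(\mathbf J)/\mathbf J$ is locally finite, hence finite. Thus $\mathbf J$ is also the identity component of the Zariski closure of $\Delta$. The countable group $\Gamma$ has only countably many finitely generated subgroups.
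\end{proof}

Consider an $M$-ergodic component of $\mu$. By Fact \ref{fact:ratner}, it is the invariant probability measure on a closed orbit of a closed subgroup $\Sigma\ge M$. As noted above, $\Sigma$ does not contain $\SL_n(\Q_p)$. By Lemma \ref{lem:nolattice}, its Lie algebra $\fs$ satisfies $d(\fs)>4$.

Let $g\Gamma$ be any point of this orbit. Then $\Delta:=\Sigma\cap g\Gamma g^{-1}$ is a lattice in $\Sigma$. Let $\fj'$ be the Lie algebra of its Zariski closure. Then $\fj'=\Ad(g)\fj$, where $\fj$ is the Lie algebra of some $J\in\mathcal J$. Apply Fact \ref{fact:borel} to the image of the invariant measure on $\Sigma/\Delta$ in the quotient of $G$ by the Zariski closure of $\Delta$. This gives $\fm\subseteq\fj'$.

Since $\Delta$ normalizes $\fs$, so does $\fj'$. Hence $\fs\supseteq[\fj',\fm]\supseteq\fj'\cap(\fw_1\oplus\fw_2)$, and so $d(\fj')\ge d(\fs)>4$. We have shown that every ergodic component of $\mu$ is concentrated on the set
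\[
\bigcup_{J\in\mathcal J}\ \big\{g\Gamma:\ g\in\mathcal Y_J,\ d(\Ad(g)\fj)>4\big\}.
\]
So $\mu$ is concentrated on it too. By the claim and Lemma \ref{lem:countable}, this set is a countable union of sets $Z(gJg^{-1})g\Gamma$ with $d(\Ad(g)\fj)>4$. Each of these is $\mu$-null by Lemma \ref{lem:null}. This contradicts $\mu\ne0$. \qed

\subsection{Around the main theorems}

For $n\ge5$ we have $h_n-(n-2)<n(n-1)/2<h_n$. So Theorems \ref{thm:main} and \ref{thm:subgroups} answer Kazhdan's question.

\begin{corollary}
Let $p$ be any prime and $n\ge5$. The growth exponent $n(n-1)/2$ is attained by a discrete approximate subgroup of $\SL_n(\Q_p)$, and by no discrete subgroup of $\GL_n(\Q_p)$. It is the largest number with this property.
\end{corollary}

For the last sentence, recall that $\SL_n(\Q_p)$ has lattices \cite{BoHa}, so the exponent $h_n$ is attained by subgroups. For $n=5$, for instance, no discrete subgroup has an exponent strictly between $9$ and $12$, while $\delta(\Lambda_{\mathrm{aff}})=10$.

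\begin{remark}
The choice of the field matters. Over $\R$ or $\mathbb F_q((t))$ the affine group $\mathbf H$ has lattices, such as $\mathbf H(\Z)$, and Lemma \ref{lem:nolattice} fails. We make no claim about Kazhdan's question over these fields.
\end{remark}

The assumption $n\ge5$ was used in Lemmas \ref{lem:bounds}(2) and \ref{lem:limit}. For $n=3,4$, representations of type $(n-1,1)$ are limits of complementary series, and our argument does not apply.

\begin{question}
\begin{enumerate}
\item For $n=3$ or $n=4$, can a discrete subgroup of $\GL_n(\Q_p)$ have exponent $n(n-1)/2$?
\item For $n\ge5$, can a discrete approximate subgroup of $\SL_n(\Q_p)$ have an exponent strictly between $h_n-(n-2)$ and $n(n-1)/2$?
\end{enumerate}
\end{question}

\begin{thebibliography}{Macd71}

\bibitem[BH18]{BH} M. Bj\"orklund and T. Hartnick, \emph{Approximate lattices}, Duke Math. J. 167 (2018).

\bibitem[Bla63]{Bla} R. J. Blattner, \emph{Positive definite measures}, Proc. Amer. Math. Soc. 14 (1963).

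\bibitem[BoHa78]{BoHa} A. Borel and G. Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978).

\bibitem[Cor90]{Cor} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem[FL23]{FL} M. Fr\k{a}czyk and M. Lee, \emph{Discrete subgroups with finite Bowen--Margulis--Sullivan measure in higher rank}, arXiv preprint, 2023.

\bibitem[HM79]{HM} R. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[Hru20]{Hru} E. Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem[KP23]{KP} K. Krupi\'nski and A. Pillay, \emph{Generalized locally compact models for approximate groups}, arXiv:2310.20683.

\bibitem[Leu03]{Leu} E. Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. 78 (2003).

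\bibitem[Mac23]{Mac} S. Machado, \emph{The structure of approximate lattices in linear groups}, arXiv:2306.09899.

\bibitem[Macd71]{Macd} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publications of the Ramanujan Institute 2, Madras, 1971.

\bibitem[MT94]{MT} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).

\bibitem[Mey72]{Mey} Y. Meyer, \emph{Algebraic numbers and harmonic analysis}, North-Holland, 1972.

\bibitem[Oh02]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Qui03]{Qui} J.-F. Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux math\'ematiques XIV (2003).

\bibitem[Rat95]{Rat} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. 77 (1995).

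\bibitem[Ric67]{Ric} R. W. Richardson, \emph{Conjugacy classes in Lie algebras and algebraic groups}, Ann. of Math. 86 (1967).

\bibitem[SY26]{SY} M. Saks and G. Yehuda, \emph{Growth of approximate groups in hyperbolic groups}, arXiv:2606.13632.

\bibitem[Ske26]{Ske} A. Skenderi, \emph{Zariski density of discrete subgroups via critical exponents and unitary representations}, arXiv:2608.04966.

\bibitem[Tad86]{Tad} M. Tadi\'c, \emph{Spherical unitary dual of general linear group over non-Archimedean local field}, Ann. Inst. Fourier 36 (1986).

\bibitem[Tao08]{Tao} T. Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008).

\bibitem[Wea26]{Wea} I. Weaver, \emph{Patterson--Sullivan theory for approximate groups}, arXiv:2611.32836.

\end{thebibliography}

\end{document}
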